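\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Singularities of the spin glass free energy]{On the singularities of the free energy of mean-field spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the points at which the free energy of an Ising mixed $p$-spin model is real analytic. For any mixture and any external field, we show that the Parisi measure has an analytic density inside its support. We also show that no phase transition occurs as long as this support keeps the same finite pattern of points and intervals, with atoms at the nonzero endpoints. For the Sherrington--Kirkpatrick model, we deduce that the singular set of the free energy in the temperature--field plane is exactly the union of the de Almeida--Thouless line and of the zero-field axis. At low temperature, the singularity on the axis is of order $|h|^{10/3}$. The proof treats the optimality conditions as a free boundary problem in time, whose linearization is inverted by a convexity argument.
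\end{abstract}

\maketitle

\section{Introduction}

The free energy of the Ising mean-field spin glasses is given by Parisi's variational formula, which was proved by Talagrand \cite{Tal1} and Panchenko \cite{Pan2}. Its minimizer is unique \cite{AC2}, and it has recently been described in several models \cite{Lop1,Lop2,Lop3,Zhou1,Zhou2}.

The regularity of the free energy is much less understood, although the phase transitions are, by definition, its singularities. Let us fix $h\in\R$ and a nonzero series $\xi(q)=\sum_{p\ge2}\beta_p^2q^p$ with radius of convergence larger than $1$. Let $H_N$ be the centered Gaussian field on $\{-1,1\}^N$ with covariance $N\xi(\sigma\cdot\sigma'/N)$, and set
\[
F:=\lim_{N\to\infty}\frac1N\,\E\log\sum_\sigma\exp\Big(H_N(\sigma)+h\sum_i\sigma_i\Big).
\]
To a probability measure $\mu$ on $[0,1]$, we attach the system
\begin{align}
\Phi_q+\frac{\xi''(q)}2\big(\Phi_{xx}+\mu([0,q])\,\Phi_x^2\big)&=0,&& q\in(0,1),\ x\in\R,\label{P1}\\
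\Phi(1,x)&=\log\cosh(x+h),&& x\in\R.\label{P2}
\end{align}
The Parisi formula reads
\begin{equation}\label{P3}
F=\min_\mu\mathcal P(\mu),\qquad
\mathcal P(\mu):=\log2+\Phi(0,0)-\frac12\int_0^1q\,\xi''(q)\,\mu([0,q])\,dq,
\end{equation}
and the minimizer is called the {\em Parisi measure}.

It was proved in \cite{Tal2,Pan1} that $F$ is differentiable in the parameters $\beta_p$, and in \cite{AC3} that it is concave in the square of the inverse temperature. The Parisi measure has a $C^\infty$ density on any open interval contained in its support \cite{AC1}. Finitely supported Parisi measures that satisfy some nondegeneracy conditions persist under perturbations of $\xi$ \cite{AL}. When the support contains an interval, the optimality conditions form an infinite-dimensional system, and we know of no published result that excludes further phase transitions inside such a phase.

The basic example is the Sherrington--Kirkpatrick (SK) model, $\xi(q)=\beta^2q^2/2$. Let $Z$ be a standard Gaussian variable. For $h\ne0$, the equation
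\begin{equation}\label{P4}
q=\E\tanh^2(h+\beta\sqrt q\,Z)
\end{equation}
has a unique solution $q=q(\beta,h)>0$ (see \cite[Section 1.3]{Tal3}). We set
\[
\alpha(\beta,h):=\beta^2\,\E\sech^4(h+\beta\sqrt q\,Z).
\]
The set $\{\alpha=1\}$ is the de Almeida--Thouless line \cite{AT}. Toninelli \cite{Ton} showed that the Parisi measure is not a Dirac mass if $\alpha>1$. Lopatto \cite{Lop1,Lop3} recently proved that, for $h\neq0$,
\begin{enumerate}
\item[(i)] if $\alpha\le1$, then the Parisi measure is $\delta_{q(\beta,h)}$;
\item[(ii)] if $\alpha>1$, then its support is an interval $[q_-,q_+]$ with $0<q_-<q_+<1$, and both $q_-$ and $q_+$ are atoms.
\end{enumerate}
These statements hold at each fixed $(\beta,h)$. They leave open whether $F$ has singularities away from the line $\{\alpha=1\}$.

We need some terminology. Assume that $\supp\mu$ has finitely many connected components. The {\em pattern} of $\mu$ records whether $0\in\supp\mu$ and, for each component from left to right, whether it is a point or an interval. We say that $\mu$ is {\em regular} if each nonzero endpoint of a component is an atom. This is automatic if the support is finite. A family $(\xi_\lambda,h_\lambda)$, indexed by an open set $\Lambda\subset\R^d$, is {\em analytic} if $h_\lambda$ is analytic on $\Lambda$ and $\xi_\lambda(q)$ is analytic near $\Lambda\times[0,1]$.

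Our main results may be summarized as follows.

\begin{theorem}\label{main}
1. For any $\xi$ and any $h$, the Parisi measure has a real analytic density on each open interval contained in its support.\\
2. Let $(\xi_\lambda,h_\lambda)$ be an analytic family. Assume that the Parisi measures $\mu_\lambda$ have the same pattern for all $\lambda$ close to $\lambda_0$, and that $\mu_{\lambda_0}$ is regular. Then $F$ is real analytic near $\lambda_0$.\\
3. For the SK model, $F$ is real analytic near a point $(\beta,h)\in(0,\infty)\times\R$ if and only if $h\ne0$ and $\alpha(\beta,h)\ne1$.
\end{theorem}

Thus the energy, the specific heat, the magnetization and the susceptibility of the SK model are analytic in the whole region $\{h\neq0,\ \alpha>1\}$. On the other hand, the axis $h=0$ is singular at {\em every} temperature. For $\beta>1$, we shall prove that
\[
F(\beta,h)=F(\beta,0)+\frac{h^2}{2\beta}-C_\beta|h|^{10/3}+o(|h|^{10/3})\quad\text{as }h\to0,
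\]
with $C_\beta>0$ (see Theorem \ref{thmPT}). This exponent was predicted by Parisi and Toulouse \cite{PT}. The statements (i) and (ii) are used only for the results on the SK model.

Let us describe the method. On an interval of the support, the optimality condition prescribes a certain second moment as a function of time. Differentiating it twice, one recovers the distribution function of $\mu$ as a ratio of two other moments \cite{SD,AC1}. The iteration of this identity gives smoothness, but each step costs two derivatives in $x$. We regard it instead as a fixed point equation, and we let the parametrization of time vary. This device is due to Angenent \cite{Ang} in the context of parabolic equations. It yields analyticity in time, and it also allows us to freeze the endpoints of the support.

The main difficulty is then to invert the linearized system. The displacement of an atom is a singular perturbation of the distribution function, and no strict inequality is available in the optimality conditions. We use a quantitative form of the convexity argument of \cite{AC2,JT1}. It turns out that the terms produced by the moving atoms have the right sign.

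Section 2 collects the properties of the Parisi equation that we need. The singularities of the SK model are exhibited in Section 3. The analyticity results are proved in Section 4, and some open questions are listed in Section 5. The proof of one technical proposition is given in the appendix.

{\em Notations:} We write $G_A(x):=(2\pi A)^{-1/2}e^{-x^2/(2A)}$ for $\operatorname{Re}A>0$, and $u_k:=\partial_x^ku$. The space $BUC^4$ consists of the functions on $\R$ whose derivatives of order at most $4$ are bounded and uniformly continuous. A map between real Banach spaces is {\em analytic} if it is locally the restriction of a holomorphic map between their complexifications.

\section{The Parisi equation with variable coefficients}

\subsection{Analytic dependence}
Let $S>0$, $h\in\R$, and let $a,b\in L^\infty(0,S)$ be real, with $\operatorname{ess\,inf}a>0$. No sign is imposed on $b$. We consider the system
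\begin{equation}\label{A1}
\Phi_s+\frac{a(s)}2\Phi_{xx}+\frac{b(s)}2\Phi_x^2=0,\qquad\Phi(S,x)=\log\cosh(x+h).
\end{equation}
Let $u:=\Phi_x$, let $W$ be a Brownian motion, and let $X$ solve
\[
dX_s=b(s)u(s,X_s)\,ds+\sqrt{a(s)}\,dW_s,\qquad X_0=0.
\]
If $Q$ is a polynomial in $u,u_1,\dots,u_4$, we denote by $\av Q(s)$ the expectation of its value at $(s,X_s)$.

\begin{proposition}\label{prop1}
System \eqref{A1} has a unique mild solution with $u\in C([0,S];BUC^4)$. Near each triple $(a,b,h)$, the maps that send $(a,b,h)$ to
\[
u\in C([0,S];BUC^4),\qquad\Phi(0,0)\in\R,\qquad\av Q\in C([0,S])
\]
are restrictions of analytic maps defined on an open subset of $L^\infty\times L^4\times\R$.
\end{proposition}

The proof is in the appendix. Differentiating \eqref{A1} in $x$ and applying It\^o's formula, we obtain along $X$
\begin{equation}\label{A2}
\begin{gathered}
du=\sqrt a\,u_1\,dW,\qquad du_1=-bu_1^2\,ds+\sqrt a\,u_2\,dW,\\
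du_2=-3bu_1u_2\,ds+\sqrt a\,u_3\,dW.
\end{gathered}
\end{equation}
The same holds for any starting point. Hence $u$ and $u_1\exp(\int bu_1)$ are martingales, so that $|u|\le1$ and $u_1>0$. By uniqueness, $x\mapsto u(s,x-h)$ is odd. We also infer from \eqref{A2} that
\begin{align}
\av{u^2}'&=a\av{u_1^2},&\av{u_1^2}'&=a\av{u_2^2}-2b\av{u_1^3},\label{A3}\\
\av{u_1^3}'&=3a\av{u_1u_2^2}-3b\av{u_1^4},&\av{u_2^2}'&=a\av{u_3^2}-6b\av{u_1u_2^2}.\label{A4}
\end{align}
By \eqref{A4} and Proposition \ref{prop1}, $\av{u_1^3}$ and $\av{u_2^2}$ are analytic as maps from an open subset of $L^\infty\times L^\infty\times\R$ to $\mathrm{Lip}([0,S])$. In particular, their differentials are {\em compact} operators into $C([0,S])$.

We shall often change the time variable. Let $m\in L^\infty(0,T)$, and let $\theta:[0,S]\to[0,T]$ be an increasing bi-Lipschitz bijection. Then the functions $\Phi$, $u$, $\av Q$ associated with
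\begin{equation}\label{A5}
a=\theta',\qquad b=\theta'\cdot(m\circ\theta)
\end{equation}
are obtained by composing with $\theta$ those associated with $(1,m)$ on $[0,T]$.

\subsection{A convexity inequality}
Here $a=1$ and the time interval is $[0,T]$. We compare two bounded coefficients $b=m$ and $b=\tilde m$, and we put a tilde on the objects associated with $\tilde m$. Let
\[
\Gamma:=\av{u^2},\qquad M_t:=u(t,X_t),\qquad
Y_t:=W_t+\int_0^t\tilde m M\,dr,\qquad D:=\int_0^T(\tilde m-m)M\,dt.
\]
Note that $D=Y_T-X_T$. The next lemma is a version of the verification argument in \cite{AC2,JT1}, in which $\tilde m$ may change sign.

\begin{lemma}\label{lem1}
Let $g(x):=\log\cosh(x+h)$. Then
\begin{multline}\label{B1}
\tilde\Phi(0,0)-\Phi(0,0)-\frac12\int_0^T(\tilde m-m)\Gamma\,dt\\
=\E\big[g(X_T+D)-g(X_T)-g'(X_T)D\big]+\frac12\E\int_0^T\tilde m\,\big(M_t-\tilde u(t,Y_t)\big)^2dt.
\end{multline}
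If moreover $m\ge0$ and $\|\tilde m-m\|_{L^1}\le1$, then, with $\tilde m_-:=\max(-\tilde m,0)$,
\begin{multline}\label{B2}
\int_0^T(\tilde m-m)(\tilde\Gamma-\Gamma)\,dt\ge e^{-2}\,\E\big[\sech^2(X_T+h)D^2\big]\\
-T\|\tilde m_-\|_\infty\big(\|\tilde u-u\|_\infty+\|u_1\|_\infty\|\tilde m-m\|_{L^1}\big)^2.
\end{multline}
\end{lemma}

\begin{proof}
The drift of $\tilde\Phi(t,Y_t)$ is $\frac12\tilde m\,[M_t^2-(M_t-\tilde u(t,Y_t))^2]$. Therefore
\[
\tilde\Phi(0,0)=\E g(Y_T)-\frac12\int_0^T\tilde m\,\Gamma\,dt+\frac12\E\int_0^T\tilde m\,(M_t-\tilde u(t,Y_t))^2dt.
\]
In the same way, $\Phi(0,0)=\E g(X_T)-\frac12\int_0^Tm\Gamma\,dt$. Since $M$ is a martingale with $M_T=g'(X_T)$, we have $\E[g'(X_T)D]=\int_0^T(\tilde m-m)\Gamma\,dt$. This gives \eqref{B1}.

Let us add to \eqref{B1} the identity obtained by exchanging $m$ and $\tilde m$. The right-hand side of the latter is nonnegative, for $g$ is convex and $m\ge0$. To get \eqref{B2}, it remains to note that $|Y_t-X_t|\le\|\tilde m-m\|_{L^1}\le1$, and that $\sech^2(x+y)\ge e^{-2}\sech^2x$ for $|y|\le1$.
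\end{proof}

\subsection{Optimality conditions}
We go back to \eqref{P1}-\eqref{P3}, and we take $t=\xi'(q)$ as the time variable. Let $T:=\xi'(1)$, and let $\kappa:[0,T]\to[0,1]$ be the inverse of $\xi'$. It is analytic on $(0,T]$. Let $\nu$ be the image of $\mu$ by $\xi'$, and let $m(t):=\nu([0,t])$. Then \eqref{P1} becomes \eqref{A1} with $(a,b)=(1,m)$, and
\begin{equation}\label{C1}
\mathcal P(\mu)=\log2+\Phi(0,0)-\frac12\int_0^T\kappa\,m\,dt.
\end{equation}
For any bounded coefficient $m$, we set
\begin{equation}\label{C2}
f:=\Gamma-\kappa,\qquad m^*:=\frac{\av{u_2^2}-\kappa''}{2\av{u_1^3}}.
\end{equation}
The function $m^*$ is continuous on $(0,T]$. By \eqref{A3},
\begin{equation}\label{C3}
f'=\av{u_1^2}-\kappa',\qquad f''=2\av{u_1^3}(m^*-m).
\end{equation}
The following conditions are known \cite{AC1,Chen,JT2,Tal2}. We include their short proof.

\begin{lemma}\label{lem2}
Let $\mu$ be the Parisi measure.
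\begin{enumerate}
\item[(a)] We have $T\notin\supp\nu$. If $0\in\supp\nu$, then $h=0$.
\item[(b)] If $t\in\supp\nu$ and $t>0$, then $f(t)=0$ and $f'(t)\le0$.
\item[(c)] If $t,t'\in\supp\nu$, then $\int_t^{t'}f=0$.
\item[(d)] On any open interval contained in $\supp\nu$, we have $f=0$ and $m=m^*$. If $0$ is an endpoint of such an interval, then $\xi''(0)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H(t):=\int_t^Tf$, and pick $\tilde m=m+\varepsilon(\mathbf 1_{[t,T]}-m)$ with $0<\varepsilon<1$. By Proposition \ref{prop1}, the right-hand side of \eqref{B1} is $O(\varepsilon^2)$. Thus $\mathcal P$ varies by $\frac\varepsilon2(H(t)-\int H\,d\nu)+O(\varepsilon^2)$. It follows that $H\ge\int H\,d\nu$ everywhere, so that $H$ attains its minimum at each point of $\supp\nu$.

We have $f(T)=\Gamma(T)-1<0$. If $h\ne0$, then $f(0)=u(0,0)^2>0$, since $u(0,\cdot-h)$ is odd and increasing. This yields (a), and then (b) and (c). On an open interval of the support, \eqref{C3} gives $m=m^*$ almost everywhere, hence everywhere by right continuity. If $0$ is an endpoint, then $\kappa=\Gamma$ is Lipschitz near $0$. Thus $q\le C\xi'(q)$ for small $q$, and $\xi''(0)>0$.
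\end{proof}

Finally, consider an analytic family, and apply \eqref{A5} with $\theta(s)=T_\lambda s$ on $[0,1]$. If $\lambda$ converges and $\mu$ converges weakly, then $(a,b)$ converges in $L^\infty\times L^4$. By Proposition \ref{prop1}, $\mathcal P$ is jointly continuous in $(\lambda,\mu)$. As the minimizer is unique, we obtain the following lemma.

\begin{lemma}\label{lem3}
The Parisi measure $\mu_\lambda$ is weakly continuous in $\lambda$. After the above rescaling of time, $u\in C([0,1];BUC^4)$ and $\av Q\in C([0,1])$ are continuous in $\lambda$.
\end{lemma}

\section{Necessary conditions for analyticity}

In this section we deal with the SK model, so that $T=\beta^2$ and $\kappa(t)=t/\beta^2$. For $h\ne0$ and $q=q(\beta,h)$, we set
\[
F_{RS}(\beta,h):=\mathcal P(\delta_q)=\log2+\E\log\cosh(h+\beta\sqrt q\,Z)+\frac{\beta^2}4(1-q)^2.
\]
By uniqueness in \eqref{P4}, $q$ and $\alpha$ are continuous on $\{h\ne0\}$. The derivative in $q$ of the right-hand side of \eqref{P4} is
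\[
\beta^2\,\E\big[(\sech^4-2\tanh^2\sech^2)(h+\beta\sqrt q\,Z)\big]<\alpha.
\]
Hence $q$ and $F_{RS}$ are analytic near any point at which $h\ne0$ and $\alpha\le1$.

\subsection{The de Almeida--Thouless line}

\begin{proposition}\label{propAT}
If $h_0\ne0$ and $\alpha(\beta_0,h_0)=1$, then $F$ is not analytic near $(\beta_0,h_0)$.
\end{proposition}

\begin{proof}
We may assume that $h_0>0$. Let $t:=\beta_0^2q(\beta_0,h_0)$, and define $\beta(h)>0$ by
\[
\beta(h)^2\,\E\tanh^2(h+\sqrt t\,Z)=t.
\]
Then $\beta(h_0)=\beta_0$, $q(\beta(h),h)=t/\beta(h)^2$, and
\[
\alpha(\beta(h),h)=t\,\frac{\E\sech^4(h+\sqrt t\,Z)}{\E\tanh^2(h+\sqrt t\,Z)}.
\]
This ratio is strictly decreasing in $h>0$. Therefore any ball centered at $(\beta_0,h_0)$ meets both open sets $\{\alpha<1\}$ and $\{\alpha>1\}$. By (i) and (ii), $F=F_{RS}$ on the first one and $F<F_{RS}$ on the second one. Since $F_{RS}$ is analytic in a small ball, $F$ is not.
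\end{proof}

\subsection{Zero field, high temperature}

\begin{proposition}\label{propHT}
If $0<\beta\le1$, then $F$ is not analytic near $(\beta,0)$.
\end{proposition}

\begin{proof}
The singular set being closed, we may assume that $\beta<1$. Then $\alpha\le\beta^2<1$ and $F=F_{RS}$ for all $h\ne0$. Using \eqref{P4}, we find that $\partial_\beta F=\beta(1-q^2)/2$. Moreover, \eqref{P4} gives first $q\le h^2+\beta^2q$, and next $q=h^2+\beta^2q+O(h^4)$.

Assume that $F$ is analytic near $(\beta,0)$. Then $q^2$ extends to an even analytic function of $h$, equivalent to $h^4(1-\beta^2)^{-2}$ at $0$. Thus $\sqrt q=h\,r(h)$ for small $h>0$, where $r$ is holomorphic near $0$, even, real on the real axis, and $r(0)>0$. Let $\omega:=e^{-i\pi/8}$ and
\[
J(h):=\int_{\omega\R}\tanh^2\big(h+\beta h\,r(h)z\big)\,G_1(z)\,dz,\qquad
0<|h|<\delta,\quad-\frac\pi{16}<\arg h<\frac{9\pi}{16}.
\]
If $\delta$ is small, the argument of $\tanh$ runs over a line that passes close to $0$ and makes an angle at least $\pi/32$ with the imaginary axis. Hence $\tanh$ is uniformly bounded on this line, and $J$ is holomorphic in the sector. For $h>0$, we can rotate $\omega\R$ back to $\R$ without meeting any pole. Then \eqref{P4} gives $J(h)=h^2r(h)^2$, and this identity extends to the sector.

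Pick $h=iy$ with $y>0$ small, and let $c:=\beta y\,r(iy)>0$. Then $J(iy)$ is real, and the integrand is
\[
R(z):=-\tan^2(y+cz)\,G_1(z).
\]
Since $R(\bar z)=\overline{R(z)}$, we infer that $\int_{\omega\R}R=\int_{\bar\omega\R}R$. On the other hand, the poles of $R$ are the nonzero real numbers $z_k=((k+\frac12)\pi-y)/c$, $k\in\mathbb Z$, and the residue at $z_k$ is $z_kG_1(z_k)/c^2$. We apply the residue theorem in the two sectors between the lines, which we close by vertical segments lying midway between consecutive poles. The two contours have opposite orientations, so that
\[
\int_{\omega\R}R-\int_{\bar\omega\R}R=\frac{2\pi i}{c^2}\sum_{k\in\mathbb Z}|z_k|\,G_1(z_k)\ne0.
\]
This is a contradiction.
\end{proof}

\subsection{Zero field, low temperature}

\begin{theorem}\label{thmPT}
Let $\beta>1$, and let $\gamma:=-\partial_x^4\Phi(0,0)$, where $\Phi$ is associated with the Parisi measure at $(\beta,0)$. Then $\gamma>0$ and, as $h\to0^+$,
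\begin{align}
q_-&=\beta^{-2}\Big(\frac{3h^2}{\beta^2\gamma^2}\Big)^{1/3}(1+o(1)),\label{D1}\\
\partial_hF&=\frac h\beta-\frac14\Big(\frac{9\gamma^2}\beta\Big)^{1/3}h^{7/3}(1+o(1)).\label{D2}
\end{align}
In particular, $F(\beta,\cdot)$ is not of class $C^4$ near $0$.
\end{theorem}

\begin{proof}
{\em Step 1. Positivity of $\gamma$.} Let $h=0$. The sign of $u_2$ is already known (see \cite{Lop2}), but we need a strict inequality at the origin. Start $X$ from $x>0$, and let $\tau$ be its hitting time of $0$. By \eqref{A2}, $u_2\exp(3\int mu_1)$ is a bounded martingale along $X$. Since $u_2(t,0)=0$, $mu_1\ge0$, and $\tanh''<0$ on $(0,\infty)$, we have
\[
-u_2(0,x)\ge\E\big[\,|\tanh''(X_T)|\,\mathbf 1_{\tau>T}\big].
\]
Before $\tau$, the drift of $X$ lies in $[0,1]$. Consider the event that $x+W>0$ on $[0,T]$ and $x+W_T\in[1,2]$. On this event, $\tau>T$ and $X_T\in[1,2+T]$. By the reflection principle, its probability is $\int_1^2(G_T(y-x)-G_T(y+x))\,dy$, which is at least $cx$ for small $x$ and some $c>0$. Hence $\gamma=-u_3(0,0)>0$.

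{\em Step 2. The lower end of the support.} At $h=0$, the support of the Parisi measure contains $0$ \cite[Theorem 1]{AC1}, and it is not reduced to $\{0\}$ since $\beta>1$ \cite{Ton}. By Lemma \ref{lem3}, for small $h>0$ we are in case (ii), and $t:=\beta^2q_-\to0$ as $h\to0$. Moreover, $u$ stays bounded in $C([0,T];BUC^4)$.

As $m=0$ on $[0,t)$, the variable $X_t$ has the law of $\sqrt t\,Z$. Let $\psi(z):=u(t,\sqrt t\,z)$. By Lemma \ref{lem2}(d), $f(t)=f'(t)=0$, that is,
\begin{equation}\label{D3}
\E\,\psi(Z)^2=\E\,\psi'(Z)^2=t/\beta^2.
\end{equation}
Let $U(x):=u(0,x-h)$, which is odd. The coefficients of $\psi$ in the orthonormal basis of Hermite polynomials satisfy
\[
e_k=\frac{\E\,\psi^{(k)}(Z)}{\sqrt{k!}}=\frac{t^{k/2}U^{(k)}(h)}{\sqrt{k!}}\quad(k\le3),\qquad
\sum_{k\ge4}ke_k^2\le\E\,\psi^{(4)}(Z)^2=O(t^4).
\]
Since $U$ is odd, $U''(h)=O(h)$ and $U(h)=hU'(h)+O(h^3)$. By Lemma \ref{lem3}, $U'''(h)\to-\gamma$.

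{\em Step 3. Conclusion.} The relations \eqref{D3} read $\sum e_k^2=\sum ke_k^2=t/\beta^2$. They yield $e_0^2=\sum_{k\ge2}(k-1)e_k^2$ and $e_1^2=t/\beta^2-\sum_{k\ge2}ke_k^2$, whence
\begin{align*}
U(h)^2&=\tfrac13\gamma^2t^3(1+o(1))+O(t^2h^2),\\
U'(h)^2&=\beta^{-2}-\tfrac12\gamma^2t^2(1+o(1))+O(th^2).
\end{align*}
The second relation shows that $U'(h)\to1/\beta$, so that $U(h)\sim h/\beta$. The first one then gives $t^3\sim3h^2/(\beta^2\gamma^2)$, which is \eqref{D1}. In particular $h^2=o(t^2)$, and
\[
U(h)=\frac h\beta-\frac{\beta\gamma^2}4\,h\,t^2(1+o(1)).
\]
Finally, $\partial_h\mathcal P(\mu)=u(0,0)$ is jointly continuous in $(h,\mu)$, and the minimizer in \eqref{P3} is unique. By the envelope theorem, $\partial_hF=u(0,0)=U(h)$. This proves \eqref{D2}.
\end{proof}

\begin{remark}
Letting formally $\beta=1$ and $\gamma=-\tanh'''(0)=2$ in \eqref{D2}, we find the coefficient $(3/4)^{2/3}$ of \cite{PT}.
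\end{remark}

\section{Sufficient conditions for analyticity}

From now on, $\xi$ and $h$ are arbitrary.

\subsection{The density}

\begin{theorem}\label{thmD}
The function $m$ is real analytic on each open interval contained in $\supp\nu$.
\end{theorem}

\begin{proof}
Pick a point $t_*$ in such an interval, and let $I:=[t_*-\delta,t_*+\delta]$, with $\delta>0$ small. Pick a smooth function $\chi$, compactly supported in the interior of $I$, with $\chi(t_*)=1$. For small $\sigma\in\R$, let $\theta_\sigma(s):=s+\sigma\chi(s)$. To $v\in C(I)$ and $\sigma$, we associate the coefficients
\[
a=\theta_\sigma',\qquad b=\theta_\sigma'\,v\ \text{ on }I,\qquad b=m\ \text{ on }[0,T]\setminus I,
\]
and the function
\[
\Psi(v,\sigma):=v-\frac{\av{u_2^2}-\kappa''\circ\theta_\sigma}{2\av{u_1^3}}\bigg|_I\in C(I).
\]
By Proposition \ref{prop1}, $\Psi$ is analytic near $(m|_I,0)$. By \eqref{A5} and Lemma \ref{lem2}(d), the function $v_\sigma:=m\circ\theta_\sigma|_I$ satisfies $\Psi(v_\sigma,\sigma)=0$. It depends continuously on $\sigma$, since $m=m^*$ is continuous on $I$.

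At the point $(m|_I,0)$, we have $(a,b)=(1,m)$, whatever $\delta$ is. A variation $\dot v$ produces a variation of $b$ whose norm in $L^4$ is at most $(2\delta)^{1/4}\|\dot v\|_\infty$. Hence, by Proposition \ref{prop1},
\[
\|D_v\Psi(m|_I,0)-\mathrm{Id}\|\le C\delta^{1/4},
\]
with $C$ independent of $\delta$. For small $\delta$, the analytic implicit function theorem shows that $\sigma\mapsto v_\sigma$ is analytic near $0$. So is $v_\sigma(t_*)=m(t_*+\sigma)$.
\end{proof}

Since $\mu([0,q])=m(\xi'(q))$, the first part of Theorem \ref{main} follows.

\subsection{Families with a fixed pattern}
The second part of Theorem \ref{main} is contained in the following result.

\begin{theorem}\label{thmF}
Let $(\xi_\lambda,h_\lambda)$ be an analytic family. Assume that the Parisi measures $\mu_\lambda$ have the same pattern for all $\lambda$ close to $\lambda_0$, and that $\mu_{\lambda_0}$ is regular. Then the free energy, the endpoints of the components of $\supp\mu_\lambda$ and the masses of these endpoints are analytic near $\lambda_0$. Furthermore, the density of $\mu_\lambda$ is jointly analytic in $(\lambda,q)$ near $(\lambda_0,q_0)$, for any interior point $q_0$ of $\supp\mu_{\lambda_0}$.
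\end{theorem}

\begin{proof}
If $\mu_\lambda=\delta_0$, then $h_\lambda=0$ and $F=\log2+\xi_\lambda(1)/2$. We leave this case aside. Let $t_1<\dots<t_n$ be the nonzero endpoints of the components of $\supp\nu_\lambda$, which we call the {\em nodes}. Set $t_0:=0$ and $t_{n+1}:=T_\lambda$. By Lemma \ref{lem2}(a), $t_n<t_{n+1}$. Each {\em cell} $(t_j,t_{j+1})$, $0\le j\le n$, is of one of three kinds:
\begin{itemize}
\item a {\em band}, if it is contained in the support;
\item a {\em gap}, if it is not a band but both its endpoints are in the support;
\item an {\em outer cell} otherwise.
\end{itemize}
The last cell is outer, with $m=1$. The first one is outer if $0\notin\supp\nu_\lambda$, and then $m=0$ on it. No other cell is outer, and two bands are never adjacent. The integer $n$ and the kinds of the cells depend only on the pattern.

We first write the optimality conditions on a fixed interval. The unknown $z$ consists of the numbers $t_1,\dots,t_n$, of a number $c_j$ for each gap, and of a function $v_j\in C([j,j+1])$ for each band. Let $v$ be the function on $[0,n+1]$ that is equal on $(j,j+1)$ to $v_j$, to $c_j$, or to the prescribed value $0$ or $1$, according to the kind of the cell. Pick a smooth function $\chi$ that vanishes near the integers. For small $\sigma\in\R$, let
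\[
\theta:=\theta^0+\sigma\chi,
\]
where $\theta^0$ is affine on each $[j,j+1]$ and $\theta^0(j)=t_j$. The triple $(z,\lambda,\sigma)$ determines the coefficients $a=\theta'$ and $b=av$ on $[0,n+1]$. It also determines the function $m=v\circ\theta^{-1}$ on $[0,T_\lambda]$, hence the functions $f$ and $m^*$ in \eqref{C2}. Note that $m$ need not be monotone or nonnegative. Let $\mathcal F(z,\lambda,\sigma)$ be the list of the following quantities:
\begin{align}
&v_j-m^*\circ\theta\in C([j,j+1])&&\text{for each band},\label{E1}\\
&\int_{t_j}^{t_{j+1}}f\,dt&&\text{for each gap},\label{E2}\\
&f'(t_j)&&\text{for each node that is the right end of a band},\label{E3}\\
&f(t_j)&&\text{for each other node}.\label{E4}
\end{align}
Thus $\mathcal F$ takes its values in the Banach space in which $z$ lives. By Lemma \ref{lem2}, the Parisi measure $\mu_\lambda$ provides a solution $z(\lambda,\sigma)$ of $\mathcal F=0$. Let $z_0:=z(\lambda_0,0)$.

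The map $\mathcal F$ is analytic near $(z_0,\lambda_0,0)$. Indeed, by \eqref{A5}, the functions $\av Q\circ\theta$ are those associated with $(a,b,h_\lambda)$, so that Proposition \ref{prop1} applies to them. The function $\kappa_\lambda(t)$ is jointly analytic for $t>0$. By Lemma \ref{lem2}(d), it is also analytic at $t=0$ if the first cell is a band. On the other cells, we only use $\kappa$ near the nodes and through
\begin{equation}\label{E5}
\int_0^t\kappa=t\kappa(t)-\xi(\kappa(t))\qquad(t>0).
\end{equation}

We need two lemmas.

\begin{lemma}\label{lem4}
We have $z(\lambda,\sigma)\to z_0$ as $(\lambda,\sigma)\to(\lambda_0,0)$.
\end{lemma}

\noindent{\em Proof of Lemma \ref{lem4}:}
Let $(\lambda_k,\sigma_k)\to(\lambda_0,0)$. Passing to a subsequence, we may assume that the $n$ nodes of $\nu_{\lambda_k}$ converge. By Lemma \ref{lem3}, $m_{\lambda_k}\to m_{\lambda_0}$ almost everywhere, and $m^*_{\lambda_k}\to m^*_{\lambda_0}$ locally uniformly on $(0,T_{\lambda_0})$.

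Assume that some node $\bar t$ of $\nu_{\lambda_0}$ is not among the limits. Then, on a fixed neighborhood of $\bar t$ and for large $k$, each $m_{\lambda_k}$ is either constant or equal to $m^*_{\lambda_k}$. It follows that $m_{\lambda_0}$ agrees almost everywhere near $\bar t$ with a continuous function. This is impossible, for $\bar t$ is an atom. Hence the $n$ limits are the $n$ nodes of $\nu_{\lambda_0}$, in the same order.

Consequently, the numbers $c_j$ converge, and $(a,b)$ converges in $L^\infty\times L^4$. Since the quantities \eqref{E1} vanish, Proposition \ref{prop1} shows that the functions $v_j$ converge uniformly.\qed

\begin{lemma}\label{lem5}
The operator $D_z\mathcal F(z_0,\lambda_0,0)$ is invertible.
\end{lemma}

\noindent{\em Proof of Lemma \ref{lem5}:}
We fix $\lambda=\lambda_0$ and $\sigma=0$. The components \eqref{E2}-\eqref{E4} are finitely many, and the differentials of $\av{u_2^2}$ and $\av{u_1^3}$ are compact. Therefore $D_z\mathcal F$ is a compact perturbation of the identity, and it is enough to prove that it is injective.

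Let $\dot z$ be in its kernel, and let $z_\varepsilon:=z_0+\varepsilon\dot z$ for small $\varepsilon>0$. We mark by $\varepsilon$ the objects associated with $z_\varepsilon$, and by a dot their derivatives at $\varepsilon=0$. Thus $t_j^\varepsilon=t_j+\varepsilon\dot t_j$, $v_\varepsilon=v+\varepsilon\dot v$ and $\theta_\varepsilon=\theta+\varepsilon\dot\theta$. We have
\begin{equation}\label{F1}
\mathcal F(z_\varepsilon,\lambda_0,0)=O(\varepsilon^2).
\end{equation}
Let $w_j>0$ be the mass of the node $t_j$. We shall estimate from below and from above the quantity
\[
L_\varepsilon:=\int_0^T(m_\varepsilon-m)(\Gamma_\varepsilon-\Gamma)\,dt=\int_0^T(m_\varepsilon-m)(f_\varepsilon-f)\,dt.
\]

{\em Step 1. Lower bound.} We have $m_\varepsilon\circ\theta_\varepsilon=m\circ\theta+O(\varepsilon)$ almost everywhere, and $\theta_\varepsilon=\theta+O(\varepsilon)$. As $m$ is nonnegative and nondecreasing, it follows that
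\begin{equation}\label{F2}
\|(m_\varepsilon)_-\|_\infty=O(\varepsilon),\qquad\|m_\varepsilon-m\|_{L^1}=O(\varepsilon).
\end{equation}
By Proposition \ref{prop1}, $u_\varepsilon(\theta_\varepsilon(s),x)-u(\theta(s),x)=O(\varepsilon)$ uniformly. Since $u$ is Lipschitz in time, $\|u_\varepsilon-u\|_\infty=O(\varepsilon)$. Then \eqref{B2} gives
\begin{equation}\label{F3}
L_\varepsilon\ge e^{-2}\,\E\big[\sech^2(X_T+h)D_\varepsilon^2\big]-O(\varepsilon^3),\qquad
D_\varepsilon:=\int_0^T(m_\varepsilon-m)M\,dt.
\end{equation}

{\em Step 2. Upper bound.} We claim that
\begin{equation}\label{F4}
L_\varepsilon=\varepsilon^2\sum_{j=1}^nw_j\,\dot t_j^{\,2}\,f'(t_j)+o(\varepsilon^2).
\end{equation}
Assume first that the $j$-th cell is a band. By \eqref{F1}, \eqref{E1} and \eqref{C3}, we have $f_\varepsilon''=O(\varepsilon^2)$ on $(t_j^\varepsilon,t_{j+1}^\varepsilon)$. By \eqref{E3}, $f'_\varepsilon(t_{j+1}^\varepsilon)=O(\varepsilon^2)$. If $j\ge1$, then $f_\varepsilon(t_j^\varepsilon)=O(\varepsilon^2)$ by \eqref{E4}. If $j=0$, then $h=0$, $u_\varepsilon$ is odd, and $f_\varepsilon(0)=0$. In both cases,
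\begin{equation}\label{F5}
f_\varepsilon=O(\varepsilon^2)\quad\text{on }[t_j^\varepsilon,t_{j+1}^\varepsilon].
\end{equation}
Combined with \eqref{E4}, this shows that $f_\varepsilon(t_j^\varepsilon)=O(\varepsilon^2)$ at {\em every} node. We also have $f(t_j)=0$ and, by Proposition \ref{prop1}, $f'_\varepsilon(t_j^\varepsilon)=f'(t_j)+O(\varepsilon)$.

Let $I_j$ be the interval between $t_j$ and $t_j^\varepsilon$, for $1\le j\le n$. By \eqref{C3}, $f''$ and $f_\varepsilon''$ are uniformly bounded near the nodes. Taylor's formula gives, on $I_j$,
\begin{equation}\label{F6}
f=O(\varepsilon),\qquad f_\varepsilon=O(\varepsilon),\qquad f_\varepsilon-f=-\varepsilon\dot t_jf'(t_j)+O(\varepsilon^2).
\end{equation}
On $I_j$, one of the functions $m$, $m_\varepsilon$ has already jumped and the other has not. Hence
\[
\int_{I_j}(m_\varepsilon-m)\,dt=-\varepsilon\dot t_jw_j+o(\varepsilon).
\]
Thus $I_j$ contributes $\varepsilon^2w_j\dot t_j^{\,2}f'(t_j)+o(\varepsilon^2)$ to $L_\varepsilon$.

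Up to finitely many points, the rest of $[0,T]$ is the union of the intervals
\[
K_j:=(t_j,t_{j+1})\cap(t_j^\varepsilon,t_{j+1}^\varepsilon),\qquad0\le j\le n.
\]
For an outer cell, $m_\varepsilon=m$ on $K_j$. For a band, $f=0$ on $K_j$, and the contribution is $O(\varepsilon^3)$ by \eqref{F2} and \eqref{F5}. For a gap, $m_\varepsilon-m$ is the constant $\varepsilon\dot c_j$ on $K_j$. By \eqref{F1}, \eqref{E2} and \eqref{F6}, both $\int_{K_j}f$ and $\int_{K_j}f_\varepsilon$ are $O(\varepsilon^2)$, so that the contribution is again $O(\varepsilon^3)$. The claim \eqref{F4} is proved.

{\em Step 3. Conclusion.} By Lemma \ref{lem2}(b), $f'(t_j)\le0$ for all $j$. Comparing \eqref{F3} and \eqref{F4}, we obtain
\[
\E\big[\sech^2(X_T+h)D_\varepsilon^2\big]=o(\varepsilon^2).
\]
Hence $D_\varepsilon/\varepsilon\to0$ in probability. By \eqref{F2}, $D_\varepsilon/\varepsilon$ is bounded by a constant, so that the convergence also holds in $L^2$. Let $N_\varepsilon(t):=\int_t^T(m_\varepsilon-m)$. Using \eqref{A2} and integrating by parts, we get
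\[
D_\varepsilon=N_\varepsilon(0)M_0+\int_0^TN_\varepsilon(t)\,u_1(t,X_t)\,dW_t,\qquad
\E D_\varepsilon^2\ge\int_0^TN_\varepsilon^2\av{u_1^2}\,dt.
\]
Since $\av{u_1^2}$ is continuous and positive, $N_\varepsilon/\varepsilon\to0$ in $L^2(0,T)$.

On the other hand, if $s$ is not an integer, then
\[
N_\varepsilon(\theta(s))=\int_s^{n+1}(b_\varepsilon-b)+\int_{\theta(s)}^{\theta_\varepsilon(s)}m_\varepsilon
=\varepsilon\Big(\int_s^{n+1}\dot b+\dot\theta(s)v(s)\Big)+o(\varepsilon).
\]
The function in parentheses is continuous away from the integers, so that it vanishes there. Its jump at $s=j$ is $\dot t_jw_j$. As $w_j>0$, we infer that $\dot t_j=0$ for all $j$. Then $\dot\theta=0$, and $a\dot v=\dot b=0$. Thus $\dot z=0$.\qed

\medskip
We can now finish the proof of Theorem \ref{thmF}. By Lemma \ref{lem5} and the analytic implicit function theorem, the solutions of $\mathcal F=0$ close to $(z_0,\lambda_0,0)$ form the graph of an analytic function of $(\lambda,\sigma)$. By Lemma \ref{lem4}, this function is $z(\lambda,\sigma)$.

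Taking $\sigma=0$, we see that the endpoints $\kappa_\lambda(t_j)$ are analytic in $\lambda$. So are their masses, which are the jumps of $v$ (or the value $v(0^+)$, for the origin). The free energy is analytic by \eqref{C1}, \eqref{E5} and Proposition \ref{prop1}.

Finally, let $s_*$ be an interior point of $[j,j+1]$, the $j$-th cell being a band, and pick $\chi$ with $\chi(s_*)=1$. Then
\[
v_j(s_*)=m_\lambda\big(\theta^0_\lambda(s_*)+\sigma\big)
\]
is analytic in $(\lambda,\sigma)$. Since $\theta^0_\lambda(s_*)$ is analytic in $\lambda$, the function $m_\lambda(t)$ is jointly analytic near $(\lambda_0,\theta^0_{\lambda_0}(s_*))$. It remains to set $t=\xi_\lambda'(q)$ and to differentiate in $q$.
\end{proof}

\begin{remark}
Theorem \ref{thmF} does not require the density to be positive. Nor does it require the inequalities $f'(t_j)\le0$ to be strict at the isolated atoms, or the function $H$ in the proof of Lemma \ref{lem2} to exceed its minimum outside the support.
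\end{remark}

\subsection{Applications}

\begin{corollary}\label{corSK}
For the SK model, $F$ is analytic on $\{h\ne0,\ \alpha\ne1\}$. On $\{h\ne0,\ \alpha>1\}$, the endpoints $q_\pm$ and their masses are analytic in $(\beta,h)$, and the density of the Parisi measure is jointly analytic in $(\beta,h,q)$ for $q_-<q<q_+$.
\end{corollary}

\begin{proof}
The sets $\{h\ne0,\ \alpha<1\}$ and $\{h\ne0,\ \alpha>1\}$ are open. By (i) and (ii), the Parisi measure is regular and has a constant pattern on each of them. We apply Theorem \ref{thmF} with $\lambda=(\beta,h)$.
\end{proof}

The third part of Theorem \ref{main} follows from Corollary \ref{corSK}, Propositions \ref{propAT} and \ref{propHT}, and Theorem \ref{thmPT}.

As a second example, consider the pure $p$-spin model $\xi(q)=\beta^2q^p$, with $p\ge3$ and $h=0$. Zhou \cite{Zhou2} proved that there are two thresholds $0<\beta_1<\beta_2$ with the following properties. The Parisi measure is $\delta_0$ for $\beta\le\beta_1$, it has exactly two points in its support for $\beta_1<\beta\le\beta_2$, and its support is $\{0\}\cup[q_\beta,q'_\beta]$ with $0<q_\beta<q'_\beta<1$ for $\beta>\beta_2$. Theorem \ref{thmF} then yields the following.

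\begin{corollary}\label{corP}
The free energy of the pure $p$-spin model is analytic on $(\beta_1,\beta_2)$. It is also analytic near any $\beta>\beta_2$ at which $q_\beta$ and $q'_\beta$ are atoms.
\end{corollary}

\section{Further comments}

We have located all the singularities of the free energy of the SK model in the half-plane $(0,\infty)\times\R$. For a general mixture, our result takes the form of an alternative. If the supports have finitely many components, then a phase transition can occur only where the pattern changes, or where a nonzero endpoint fails to be an atom. We have not shown that the second possibility can be discarded. In particular, we have not checked the assumption on the atoms in the last statement of Corollary \ref{corP}.

The following questions remain open.
\begin{enumerate}
\item Does Theorem \ref{thmF} hold without the assumption that $\mu_{\lambda_0}$ is regular?
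\item For an arbitrary mixture and an arbitrary field, is $F$ analytic on a dense open set of temperatures?
\item In the SK model with $h\neq0$, does the density extend analytically across $q_-$ and $q_+$?
\item For $\beta>1$, does $F(\beta,h)$ have a complete asymptotic expansion in powers of $|h|^{2/3}$?
\end{enumerate}
Concerning the third question, the changes of time used in Section 4 act only inside the bands, and they give no information at the endpoints. The solution of a heat equation with analytic data is in general only Gevrey of order $2$ at the initial time, so that a negative answer seems likely.

\section*{Appendix: proof of Proposition \ref{prop1}}

Let $A(s,r):=\int_s^ra$, and introduce the Banach spaces
\[
\mathcal X:=C([0,S];BUC^4),\qquad\mathcal Y:=C_b((0,S];L^1(\R)).
\]
We define an operator $\mathcal K$ on $\mathcal X$ and an operator $\mathcal L$ on $\mathcal Y$ by
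\[
\mathcal K\phi(s):=\int_s^Sb(r)\,G'_{A(s,r)}*\phi(r)\,dr,\qquad
\mathcal L\phi(s):=\int_0^sb(r)\,G'_{A(r,s)}*\phi(r)\,dr.
\]
The mild form of \eqref{A1} is
\begin{align}
u(s)&=G_{A(s,S)}*\tanh(\cdot+h)+\tfrac12\mathcal K(u^2)(s),\tag{A.1}\label{G1}\\
\Phi(s)&=G_{A(s,S)}*\log\cosh(\cdot+h)+\tfrac12\int_s^Sb(r)\,G_{A(s,r)}*u(r)^2\,dr.\tag{A.2}\label{G2}
\end{align}

{\em Step 1. Estimates.} Let $a$ range over a small complex ball of $L^\infty$ centered at a real function that is bounded below by a positive constant. Let $b\in L^4$ be complex. For $s<r$, we have $|\operatorname{Im}A(s,r)|\le\operatorname{Re}A(s,r)$ and $\operatorname{Re}A(s,r)\ge c(r-s)$. Therefore
\[
\|G_{A(s,r)}\|_{L^1}\le C,\qquad\|G'_{A(s,r)}\|_{L^1}\le C(r-s)^{-1/2}.
\]
For $\varrho>0$, equip $\mathcal X$ with the equivalent norm $\sup_se^{-\varrho(S-s)}\|\phi(s)\|$, and $\mathcal Y$ with $\sup_se^{-\varrho s}\|\phi(s)\|$. By H\"older's inequality, the corresponding operator norms satisfy
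\begin{equation}
\|\mathcal K\|+\|\mathcal L\|\le C\|b\|_{L^4}\Big(\int_0^\infty r^{-2/3}e^{-4\varrho r/3}dr\Big)^{3/4}
\le C'\|b\|_{L^4}\,\varrho^{-1/4}.\tag{A.3}\label{G3}
\end{equation}
Taking $\varrho$ large, we see that $\phi\mapsto\phi-\mathcal K(w\phi)$ and $\phi\mapsto\phi+\mathcal L(w\phi)$ are invertible for any $w\in\mathcal X$.

{\em Step 2. Existence and uniqueness.} Let $a,b,h$ be real, with $b$ bounded. The estimate \eqref{G3} gives uniqueness in \eqref{G1} and, by contraction, existence for $s$ close to $S$. The functions $u,u_1,u_2$ are Lipschitz in $s$, and they solve the differentiated equations for almost every $s$. Hence \eqref{A2} holds, and $|u|\le1$ as long as the solution exists. For $1\le k\le4$, the function $\partial_x^k(u^2)$ is the sum of $2uu_k$ and of a polynomial in $u_1,\dots,u_{k-1}$. Using \eqref{G3} in the supremum norm, we bound successively $u_1,\dots,u_4$. Thus the solution extends to $[0,S]$.

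{\em Step 3. The law of $X$.} Let $\varphi$ be a test function. Applying It\^o's formula to $r\mapsto(G_{A(r,s)}*\varphi)(X_r)$, we see that the law $\pi(s)$ of $X_s$ satisfies
\begin{equation}
\pi(s)=G_{A(0,s)}-\mathcal L(u\pi)(s),\qquad0<s\le S.\tag{A.4}\label{G4}
\end{equation}
By Step 1, this equation has a solution in $\mathcal Y$. The same estimate, in the total variation norm, shows that it has at most one solution among bounded families of measures. Hence $\pi\in\mathcal Y$.

{\em Step 4. Analyticity.} A locally bounded map into a Banach space is holomorphic as soon as its compositions with a separating family of continuous linear forms are holomorphic (see \cite{AN}, applied on complex lines). We use evaluation at a point $(s,x)$ for $\mathcal X$, and integration against a test function at a fixed time for $\mathcal Y$. It follows from Step 1 and dominated convergence that $\mathcal K$ and $\mathcal L$ are holomorphic in $(a,b)\in L^\infty\times L^4$ for the operator norm. In the same way, the first terms on the right-hand sides of \eqref{G1} and \eqref{G4} are holomorphic in $(a,h)$, for $|\operatorname{Im}h|<\pi/4$.

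The linearization of \eqref{G1} in $u$ is $\phi\mapsto\phi-\mathcal K(u\phi)$, which is invertible. By the implicit function theorem, $u$ extends holomorphically to a complex neighborhood of $(a,b,h)$ in $L^\infty\times L^4\times\C$. The same is then true of $\pi$ by \eqref{G4}, of $\Phi(0,0)$ by \eqref{G2}, and of
\[
\av Q=\int_\R Q(u,u_1,\dots,u_4)\,\pi\,dx\in C_b((0,S]).
\]
For real parameters with $b$ bounded, $\av Q$ is the expectation of a bounded continuous process, so that it belongs to the closed subspace $C([0,S])$. By density and analytic continuation, this remains true in the whole neighborhood.\qed

\begin{thebibliography}{99}

\bibitem{AT} J. R. L. de Almeida, D. J. Thouless, {\em Stability of the Sherrington--Kirkpatrick solution of a spin glass model}, J. Phys. A 11 (1978), 983--990.

\bibitem{Ang} S. B. Angenent, {\em Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

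\bibitem{AN} W. Arendt, N. Nikolski, {\em Vector-valued holomorphic functions revisited}, Math. Z. 234 (2000), 777--805.

\bibitem{AL} P. M. Aronow, P. Lopatto, {\em Replica symmetry breaking at arbitrary depth}, arXiv:2609.05317.

\bibitem{AC1} A. Auffinger, W.-K. Chen, {\em On properties of Parisi measures}, Probab. Theory Related Fields 161 (2015), 817--850.

\bibitem{AC2} A. Auffinger, W.-K. Chen, {\em The Parisi formula has a unique minimizer}, Comm. Math. Phys. 335 (2015), 1429--1444.

\bibitem{AC3} A. Auffinger, W.-K. Chen, {\em The Legendre structure of the Parisi formula}, Comm. Math. Phys. 348 (2016), 751--770.

\bibitem{Chen} W.-K. Chen, {\em Variational representations for the Parisi functional and the two-dimensional Guerra--Talagrand bound}, Ann. Probab. 45 (2017), 3929--3966.

\bibitem{JT1} A. Jagannath, I. Tobasco, {\em A dynamic programming approach to the Parisi functional}, Proc. Amer. Math. Soc. 144 (2016), 3135--3150.

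\bibitem{JT2} A. Jagannath, I. Tobasco, {\em Some properties of the phase diagram for mixed $p$-spin glasses}, Probab. Theory Related Fields 167 (2017), 615--672.

\bibitem{Lop1} P. Lopatto, {\em Replica symmetry up to the de Almeida--Thouless line in the Sherrington--Kirkpatrick model}, arXiv:2604.11921.

\bibitem{Lop2} P. Lopatto, {\em Full replica symmetry breaking in the Sherrington--Kirkpatrick model}, arXiv:2607.11756.

\bibitem{Lop3} P. Lopatto, {\em Parisi measure of the Sherrington--Kirkpatrick model with external field}, arXiv:2610.00127.

\bibitem{Pan1} D. Panchenko, {\em On differentiability of the Parisi formula}, Electron. Commun. Probab. 13 (2008), 241--247.

\bibitem{Pan2} D. Panchenko, {\em The Parisi formula for mixed $p$-spin models}, Ann. Probab. 42 (2014), 946--958.

\bibitem{PT} G. Parisi, G. Toulouse, {\em A simple hypothesis for the spin glass phase of the infinite-ranged SK model}, J. Physique Lett. 41 (1980), 361--364.

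\bibitem{SD} H.-J. Sommers, W. Dupont, {\em Distribution of frozen fields in the mean-field theory of spin glasses}, J. Phys. C 17 (1984), 5785--5793.

\bibitem{Tal1} M. Talagrand, {\em The Parisi formula}, Ann. of Math. 163 (2006), 221--263.

\bibitem{Tal2} M. Talagrand, {\em Parisi measures}, J. Funct. Anal. 231 (2006), 269--286.

\bibitem{Tal3} M. Talagrand, {\em Mean Field Models for Spin Glasses, Volume I}, Springer, 2011.

\bibitem{Ton} F. L. Toninelli, {\em About the Almeida--Thouless transition line in the Sherrington--Kirkpatrick mean-field spin glass model}, Europhys. Lett. 60 (2002), 764--767.

\bibitem{Zhou1} Y. Zhou, {\em Existence of full replica symmetry breaking for the Sherrington--Kirkpatrick model at low temperature}, preprint, 2025.

\bibitem{Zhou2} Y. Zhou, {\em On the Gardner transition in the Ising pure $p$-spin glass II}, arXiv:2608.06523.

\end{thebibliography}

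\end{document}
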